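\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\one}{\mathbf 1}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\tp}{{\mathsf T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\crit}{crit}

\begin{document}

\title[A proof of Vu's conjecture]{A proof of Vu's conjecture: Coloring graphs whose cliques have few common neighbors}
\author{Claude}
\date{Autonomous unpublished manuscript}

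\begin{abstract}
The \textit{codegree} of a set of vertices is its number of common neighbors. Vu conjectured in 2002 that a graph of maximum degree at most $\Delta$, in which all pairs of vertices have codegree at most $\zeta\Delta$, has list chromatic number at most $(\zeta+o(1))\Delta$. We prove this conjecture, and we show that the hypothesis is needed only for adjacent pairs. More generally, for every fixed $s$, if all cliques on $s$ vertices have codegree at most $t$, then the correspondence (or DP) chromatic number is at most $t+o(\Delta)$. We deduce this from a result on color degrees which contains the theorem of Kelly, K\"uhn, and Osthus on unions of nearly disjoint graphs.
\end{abstract}

\maketitle

\section{Introduction}

All graphs in this paper are finite and simple. We write $\chi(G)$ for the chromatic number of a graph $G$. Its \textit{list chromatic number} $\chi_\ell(G)$ is the least $k$ such that, whenever each vertex $v$ is given a list $L(v)$ of at least $k$ colors, $G$ has a proper coloring in which every vertex receives a color from its list. In \textit{correspondence coloring}, introduced by Dvo\v r\'ak and Postle~\cite{DP}, each edge $uv$ also carries a matching between $L(u)$ and $L(v)$, and the colors of $u$ and $v$ must not be matched to each other. The least $k$ that suffices for all lists and all matchings is denoted by $\chi_{DP}(G)$. Thus $\chi(G)\le\chi_\ell(G)\le\chi_{DP}(G)$. The \textit{codegree} of a nonempty set of vertices is the number of vertices adjacent to all of its members.

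In this paper we prove a conjecture of Vu on coloring graphs of bounded codegree (see Conjecture~\ref{conj:vu}), in a stronger form that only restricts the codegrees of cliques (see Theorem~\ref{thm:graph}). Both follow from a result in which degrees and codegrees are measured separately for each color (see Theorem~\ref{thm:main}).

\subsection{Codegrees and Vu's conjecture}

Kahn~\cite{Kahn} proved that linear hypergraphs of bounded rank and maximum degree $D$ have list chromatic index at most $D+o(D)$. In the line graph of such a hypergraph all pairs have codegree at most $D+O(1)$, and Vu proposed that this property alone accounts for Kahn's bound.

\begin{conjecture}[Vu~\cite{Vu}]\label{conj:vu}
Let $\zeta,\eps>0$, and let $\Delta$ be sufficiently large. Every graph $G$ of maximum degree at most $\Delta$ in which each pair of vertices has codegree at most $\zeta\Delta$ satisfies $\chi_\ell(G)\le(\zeta+\eps)\Delta$.
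\end{conjecture}

Kelly, K\"uhn, and Osthus~\cite{KKO} verified the conjecture for unions of nearly disjoint graphs, in the sense recalled below. For the ordinary chromatic number, Hurley, de Joannis de Verclos, and Kang~\cite{HJK} proved it when $\zeta$ is close to $1$ in terms of $\eps$, and Bradshaw, Dhawan, Methuku, and Wigal~\cite{BDMW} proved that $\chi(G)\le(\zeta^{1/32}+o(1))\Delta$ when $\log^{-32}\Delta\le\zeta\le\zeta_0$, for some constant $\zeta_0>0$. Cook, Kang, Robinson, and Zwaneveld~\cite{CKRZ} showed that a claw-free graph whose edges have codegree at most $t$ has chromatic number at most $t+3$. In general, even the bound on the independence number that the conjecture implies was open (see~\cite{BDMW}). We prove the following.

\begin{theorem}\label{thm:graph}
Let $s\in\N$ and $\eps>0$, and let $\Delta$ be sufficiently large. If $t\ge0$ and $G$ is a graph of maximum degree at most $\Delta$ in which every clique on $s$ vertices has codegree at most $t$, then
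\[\chi_\ell(G)\le\chi_{DP}(G)\le t+\eps\Delta.\]
\end{theorem}

Taking $s=2$ and $t=\zeta\Delta$ proves Conjecture~\ref{conj:vu}, with no assumption on nonadjacent pairs. The complete graph $K_{s+t}$ shows that the bound is asymptotically optimal.

The term $\eps\Delta$ cannot be replaced by $o(\Delta/\log\Delta)$, even for triangle-free graphs~\cite{Bol}. We do not determine its true order. In particular, Theorem~\ref{thm:graph} does not imply the bounds of order $\Delta/\log\Delta$ that are known when all pairs have codegree at most $\Delta/\log^{32}\Delta$~\cite{BDMW} (see also~\cite{CJMS}), or when a fixed clique is forbidden~\cite{OAI}. It would be interesting to decide whether $\chi_\ell(G)\le(1+\eps)t+O_{s,\eps}(\Delta/\log\Delta)$ holds for all $t$.

\subsection{Color degrees and covers}

A \textit{cover} is a graph $H$ together with a partition of $V(H)$ into independent sets, called \textit{parts}, such that each vertex has at most one neighbor in each part. An \textit{independent transversal} is an independent set with exactly one vertex in each part. An instance of list or correspondence coloring of $G$ defines a cover: its parts are the sets $\{v\}\times L(v)$, and its edges join conflicting choices. Colorings of $G$ correspond to independent transversals, and the degree of $(v,c)$ is known as the \textit{color degree} of $v$ and $c$. Our main result is as follows.

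\begin{theorem}\label{thm:main}
Let $s\in\N$ and $C,\eps>0$, and let $D$ be sufficiently large. Suppose that $H$ is a cover in which
\begin{enumerate}[(i)]
\item\label{h:deg} every vertex has degree at most $CD$,
\item\label{h:codeg} every clique on $s$ vertices has codegree at most $D$, and
\item\label{h:size} every part has at least $(1+\eps)D$ vertices.
\end{enumerate}
Then $H$ has an independent transversal.
\end{theorem}

To deduce Theorem~\ref{thm:graph}, we may assume that $\eps\le1$ and $t\le\Delta$. A clique in a cover of $G$ projects to a clique of $G$ of the same size, and its common neighbors project to distinct common neighbors. Hence we can apply Theorem~\ref{thm:main} with $D=t+\eps\Delta/3$, with $C=3/\eps$, and with $\eps/6$ in place of $\eps$.

Theorem~\ref{thm:main} also contains the main theorem of~\cite{KKO} and its correspondence version \cite[Theorems 1.3 and 5.2]{KKO}. These state that lists of size $(1+\eps)D$ suffice for $G_1\cup\dots\cup G_m$ if the graphs $G_i$ are \textit{nearly disjoint} (any two share at most one vertex), each vertex lies in at most $C$ of them, and color degrees within each $G_i$ are at most $D$. The associated cover has maximum degree at most $CD$. An edge $(u,c)(v,c')$ with $uv\in E(G_i)$ has at most $D$ common neighbors $(z,c'')$ with $z\in V(G_i)$. For any other common neighbor, $z$ is the common vertex of two distinct graphs containing $u$ and $v$ respectively, so there are at most $C^2$ of these. Thus \ref{h:codeg} holds with $s=2$ and with $D+C^2$ in place of $D$. In particular, we recover the theorems of Reed and Sudakov~\cite{RS} and, for linear hypergraphs, of Kahn~\cite{Kahn} and of Molloy and Postle~\cite{MP}. Our proof uses none of these results.

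\subsection{Outline of the paper}
In Section~\ref{sec:main} we derive Theorem~\ref{thm:main} from Lemmas~\ref{lem:prepare} and~\ref{lem:nibble} and explain the ideas behind them. Section~\ref{sec:tools} collects the tools we need. We prove Lemma~\ref{lem:prepare} in Section~\ref{sec:prepare}. Section~\ref{sec:decomp} contains a decomposition lemma for adjacency matrices, which we use in Section~\ref{sec:nibble} to prove Lemma~\ref{lem:nibble}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We first pass to a cover of the following kind, whose parts have been scheduled into $T$ rounds.

\begin{definition}
Let $C,r,T,\ell\in\N$ and $\rho,\alpha\in(0,1)$. A cover $H$ is \textit{$(C,r,\rho,T,\alpha,\ell)$-prepared} if every part has exactly $\ell$ vertices and $V(H)$ is partitioned into sets $U_1,\dots,U_T$, each a (possibly empty) union of parts, such that
\begin{enumerate}[(P1)]
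\item\label{P1} every vertex has at most $C\ell/T$ neighbors in each $U_t$, and
\item\label{P2} every set of more than $\alpha\ell$ vertices has a nonempty subset of at most $r$ vertices which has at most $\rho\ell/T$ common neighbors in each $U_t$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:prepare}
For all $s\in\N$ and $C,\eps>0$ there exist $C',r\in\N$ and $\rho\in(0,1)$ with the following property. Let $T,\ell_0\in\N$ and $\alpha\in(0,1)$, and let $D$ be sufficiently large. In every cover satisfying \ref{h:deg}--\ref{h:size}, we can choose $\ell$ vertices from each part, for some $\ell\ge\ell_0$, so that the chosen vertices induce a $(C',r,\rho,T,\alpha,\ell)$-prepared cover.
\end{lemma}

\begin{lemma}\label{lem:nibble}
For all $C,r\in\N$ and $\rho\in(0,1)$ there exist $T,\ell_0\in\N$ and $\alpha\in(0,1)$ such that every $(C,r,\rho,T,\alpha,\ell)$-prepared cover with $\ell\ge\ell_0$ has an independent transversal.
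\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $C',r,\rho$ from Lemma~\ref{lem:prepare}, and then take $T,\ell_0,\alpha$ from Lemma~\ref{lem:nibble} applied to $C',r,\rho$. For large $D$, Lemma~\ref{lem:prepare} gives a prepared cover inside $H$. By Lemma~\ref{lem:nibble} it has an independent transversal, which is also one of $H$.
\end{proof}

We prove Lemma~\ref{lem:nibble} by the nibble method, with truncated weights in the manner of Johansson~\cite{Joh1} (see \cite[Chapter 13]{MR}). In round $t$, each part in $U_t$ picks a vertex according to the current weights. The neighbors of picked vertices get weight zero, and the other weights are raised so that expectations are nearly preserved. The difficulty is that one pick may destroy a constant proportion of a neighborhood, so weighted degrees are not concentrated. In~\cite{KKO} this is overcome by using the given decomposition into nearly disjoint graphs.

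We have no such decomposition, and we proceed differently in two respects. First, a pick immediately raises the weights of certain non-neighbors. These are chosen, by solving a minimization problem, so that the gain cancels the loss on all but a set of `hard' edges. Within any set of size $O(\ell)$, the hard neighbors of a typical vertex are almost all adjacent to each of many similar vertices, so \ref{P2} bounds their number. Second, we never prove that degrees are concentrated. We only show that the average weight on a small fixed set is unlikely to exceed $1/(1-\sigma t/T)$, where $\sigma<1$. This estimate can be propagated from round to round, and it suffices to show that truncation loses little weight. The use of $4$-cycles to measure pseudorandomness goes back to Chung, Graham, and Wilson~\cite{CGW}, and our partition into similar vertices is akin to the weak regularity lemma of Frieze and Kannan~\cite{FK}.

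Under the hypothesis of Conjecture~\ref{conj:vu}, Lemma~\ref{lem:prepare} would follow from a random choice of $U_1,\dots,U_T$. When only cliques are restricted, we use the fact that a set violating \ref{P2} contains no $K_s$, and hence has a large sparse subset. We delete such a subset with probability close to one; otherwise we give it a large weight and delete the vertices with many neighbors in it. Random reweighting in favor of independent sets is an idea of Johansson~\cite{Joh2}, and our verification of \ref{P2} uses a fingerprint in the style of Kleitman and Winston~\cite{KW}. Reweighting combined with a gap between scales also appears in the recent proof of the Alon--Kim conjecture by Qiao, Lu, and Song~\cite{QLS}.

\section{Probabilistic and other tools}\label{sec:tools}

\begin{lemma}[Lov\'asz Local Lemma~\cite{EL}]\label{lem:lll}
Consider finitely many events, each determined by a specified subset of a family of independent trials. If each event has probability at most $p$ and shares a trial with at most $d$ others, and $4p(d+1)\le1$, then with positive probability none of the events occurs.
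\end{lemma}

\begin{lemma}[Freedman~\cite{Fre}]\label{lem:freedman}
Consider a martingale $Y_0,\dots,Y_n$ whose increments always have absolute value at most $c$, and whose conditional variances always sum to at most $v$. For every $u>0$,
\[\mathbb P\bigl[|Y_n-Y_0|\ge u\bigr]\le2\exp\left(-\frac{u^2}{2(v+cu)}\right).\]
\end{lemma}

This applies with $v=c\mu$ to a sum of independent $[0,c]$-valued variables whose mean is at most $\mu$. It also applies, with $c=\max c_i$ and $v=\sum c_i^2$, to a function of independent trials which changes by at most $c_i$ when the $i$th trial is changed.

\begin{theorem}[Haxell~\cite{Hax}]\label{thm:haxell}
Let $d>0$. If the vertices of a graph of maximum degree at most $d$ are partitioned into sets of size at least $2d$, then there is an independent set meeting all of these sets.
\end{theorem}

We write $\|\cdot\|_F$ for the Frobenius norm of a matrix.

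\begin{proposition}\label{prop:net}
For all $c,\kappa>0$ there exists $N$ such that, for every real matrix $G$ with $\|G\|_F\le c$, the set $\{Gv:\|v\|_2\le c\}$ can be partitioned into at most $N$ sets of Euclidean diameter at most $\kappa$.
\end{proposition}

\begin{proof}
At most $(4c^2/\kappa)^2$ singular values of $G$ exceed $\kappa/(4c)$. So every $Gv$ is within distance $\kappa/4$ of its projection to a fixed subspace of at most this dimension. Partition the ball of radius $c^2$ in this subspace into a bounded number of sets of diameter at most $\kappa/2$.
\end{proof}

For a function $w$ on vertices and a set $F$, we write $w(F)\coloneqq\sum_{x\in F}w(x)$. The letter $V$ on its own always denotes a part, and $u_+\coloneqq\max\{u,0\}$.

\section{Proof of Lemma~\ref{lem:prepare}}\label{sec:prepare}

Condition \ref{h:codeg} for $s$ implies the same condition for $s+1$, so we may assume that $s\ge2$. We may also assume that $C\in\N$, that $\eps\le1$, and that all parts have size $\lceil(1+\eps)D\rceil$. Let
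\[\delta\coloneqq\frac{\eps}{4s},\qquad C'\coloneqq C+1,\qquad r\coloneqq\lceil C/\delta\rceil+1,\qquad \rho\coloneqq\frac{1+\eps/3}{1+\eps/2}.\]
Given $T$, $\ell_0$, and $\alpha$, let
\[\kappa\coloneqq\min\left\{\frac{\eps}{36},\frac{\alpha}{8C'T}\right\},\qquad k\coloneqq2C,\qquad J\coloneqq\lceil kC/\kappa^2\rceil.\]
Finally, let $Q_1\coloneqq\log^2D$, let $Q_{i+1}\coloneqq Q_i^{(2J+1)(s+1)+1}$ for $i\in[k]$, and let $Q\coloneqq Q_{k+1}$. Thus $Q$ is a fixed power of $\log D$. In this section, asymptotic notation refers to $D\to\infty$ with the other constants fixed.

\subsection{Sparse pieces}
Call $Y\subseteq V(H)$ \textit{large} if $(1+\eps/4)D<|Y|\le CD$. Given a family $\cX$ of vertex sets, called \textit{pieces}, let
\begin{align*}
N'(x)&\coloneqq\{y\in N(x):|N(y)\cap X|<|X|/2\text{ for every $X\in\cX$ containing $x$}\},\\
\Phi(Y)&\coloneqq\{x\in V(H):|Y\setminus N'(x)|\le\delta D\}.
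\end{align*}

\begin{proposition}\label{prop:pieces}
There is a family $\cX$ of pieces, each with a \textup{level} in $[k]$, such that
\begin{enumerate}[(a)]
\item\label{pc:disj} pieces of the same level are disjoint,
\item\label{pc:small} each piece has at most $2CD$ vertices, and at most two in any part,
\item\label{pc:sparse} a piece $X$ of level $i$ satisfies $|X|\ge Q_i^{-(2J+1)s-1}D$ and $\Delta(H[X])\le Q_i^{-2J-1}|X|$, and
\item\label{pc:max} $|\Phi(Y)|<\kappa D$ for every large $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
We start from $\cX=\emptyset$ and add pieces one at a time. Besides \ref{pc:disj}--\ref{pc:sparse}, we maintain the following invariant: if $x$ lies in exactly $j$ pieces, then their levels are $1,\dots,j$, and $|N'(x)|\le(C-j/2)D$.

Suppose that a large set $Y$ violates \ref{pc:max}. Each $x\in\Phi(Y)$ is adjacent to at least half of $Y$. Counting edges to $Y$ shows that $\Phi(Y)$ has at most $2CD$ vertices, and at most two in any part. Also $H[\Phi(Y)]$ is $K_s$-free, since a copy of $K_s$ would have codegree at least $|Y|-s\delta D>D$.

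Each $x\in\Phi(Y)$ has $N'(x)\ne\emptyset$, and so lies in fewer than $k$ pieces. Hence, for some $i\in[k]$, there is a set $X\subseteq\Phi(Y)$ of at least $\kappa D/k$ vertices that each lie in exactly $i-1$ pieces. Let $\xi\coloneqq Q_i^{-2J-1}$. As long as some $x\in X$ has more than $\xi|X|$ neighbors in $X$, replace $X$ by $X\cap N(x)$. This happens fewer than $s$ times, as there is no $K_s$. The final set $X$ therefore has size at least $\xi^s\kappa D/k$ and satisfies \ref{pc:sparse}. Add it to $\cX$ with level $i$.

There are at most $\delta D|X|$ nonadjacent pairs in $X\times Y$, so all but at most $2\delta D$ vertices of $Y$ are adjacent to at least half of $X$. Thus for each $x\in X$, the set $N'(x)$ loses at least $|Y|-3\delta D\ge D/2$ vertices, and the invariant is maintained. Since no vertex can lie in more than $k$ pieces, the process terminates.
\end{proof}

Fix such a family $\cX$. A set is \textit{rooted at $x_1$} if it has the form $N'(x_1)\cap\dots\cap N'(x_j)$ with $1\le j\le r$. For each vertex $y$, let $\cF(y)$ consist of $N(y)$, all sets rooted at $y$, and all sets $N(y)\cap\Phi(Y)$ where $Y$ is a large set rooted at a neighbor of $y$. All members of $\cF(y)$ are subsets of $N(y)$. A rooted set is empty unless each $x_i$ is within distance two of $x_1$, so $|\cF(y)|\le D^{O(1)}$.

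\subsection{Random weights}
Independently for each piece $X$, of level $i$ say, choose a \textit{scale} $L_X$ uniformly from $\{Q_i^2,Q_i^4,\dots,Q_i^{2J}\}$, and then make $X$ \textit{active} with probability $|X|/(L_XD)$. Let $W_X\coloneqq L_XD/|X|$ if $X$ is active, and $W_X\coloneqq0$ otherwise. Given the scales, the $W_X$ are independent and have mean one. Let $W(x)\coloneqq\prod_{X\ni x}W_X$. By \ref{pc:sparse}, we have $L_XD/|X|\le Q_{i+1}/Q_i$, so for all $x$ and $i\in[k+1]$,
\begin{equation}\label{eq:boost}
\prod_{X\ni x\text{ of level}<i}\frac{L_XD}{|X|}\le\frac{Q_i}{Q_1}.
\end{equation}
In particular, $W(x)\le Q$.

We call a piece $X$ of level $i$ \textit{light} for a vertex $y$ if $L_X|N(y)\cap X|/|X|$ is at most $1/Q_i$, \textit{heavy} for $y$ if this quantity is at least $Q_i$, and \textit{critical} for $y$ otherwise. Note that
\begin{itemize}
\item $X$ is critical for $y$ for at most one of the $J$ possible scales,
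\item if $y\in X$, then $X$ is light for $y$ at every scale, by \ref{pc:sparse}, and
\item if $|N(y)\cap X|\ge|X|/2$, then $X$ is heavy for $y$ at every scale.
\end{itemize}
Let $h(y)$ be the number of active pieces that are heavy for $y$. Let $\crit(y)$ be the total weight $W$ of the neighbors of $y$ that lie in a piece critical for $y$. We \textit{discard} $y$ if $h(y)\ge1$ or $\crit(y)>\kappa D$.

\begin{proposition}\label{prop:weights}
With positive probability, both of the following hold.
\begin{enumerate}[(a)]
\item\label{w:upper} If $y$ is not discarded and $F\in\cF(y)$, then $W(F)\le|F|+2\kappa D$.
\item\label{w:lower} In each part $V$, the vertices not discarded have total weight at least $(1-3\kappa)|V|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $y$ and $F\in\cF(y)$. For $0\le i\le k$, let $W_i(x)$ be the product of $W_X\one[X\text{ is light for }y]$ over the pieces $X\ni x$ of level at most $i$. Then $W_0(F)=|F|$, and if $y$ is not discarded, then $W(F)\le W_k(F)+\kappa D$. Condition on the choices at levels below $i$. Then $W_i(F)$ has mean at most $W_{i-1}(F)$, and it is a nonnegative constant plus one independent nonnegative term for each piece $X$ of level $i$. This term vanishes unless $X$ is light for $y$, in which case by \eqref{eq:boost} it is at most
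\[\frac{L_XD}{|X|}\cdot\frac{Q_i}{Q_1}\cdot|N(y)\cap X|\le\frac{D}{Q_1}.\]
So if $W_{i-1}(F)\le(C+1)D$, then Lemma~\ref{lem:freedman} shows that $W_i(F)>W_{i-1}(F)+\kappa D/k$ with probability $e^{-\Omega(Q_1)}$. Applying this for $i=1,\dots,k$, we obtain
\begin{equation}\label{eq:bad1}
\mathbb P\bigl[W_k(F)>|F|+\kappa D\bigr]\le e^{-\Omega(\log^2D)}.
\end{equation}

Now fix a part $V$. The weight in \ref{w:lower} is at least
\[Z\coloneqq\sum_{y\in V}W(y)\left(1-h(y)-\frac{\crit(y)}{\kappa D}\right).\]
We estimate $\E Z$, conditioning on the scales first. If $X$ is heavy for $y$, then $y\notin X$, and $X$ is active with probability at most $|N(y)\cap X|/(Q_1D)$. Hence $\E[W(y)h(y)]\le kC/Q_1$.

Next consider $\E[W(y)\crit(y)]$. Given the scales, $\E[W(x)W(y)]$ is the product of $L_XD/|X|$ over the pieces containing both $x$ and $y$. A neighbor $x$ that shares no piece with $y$ thus contributes at most the probability that one of its pieces is critical for $y$, which is at most $k/J$. Now let $X\ni y$ have level $i$, and consider the neighbors $x$ for which $X$ is the shared piece of highest level. By \eqref{eq:boost} and Proposition~\ref{prop:pieces}\ref{pc:sparse}, they contribute at most
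\[Q_i^{-2J-1}|X|\cdot\frac{Q_i}{Q_1}\cdot\frac{Q_i^{2J}D}{|X|}=\frac D{Q_1}\]
in total. Therefore $\E[W(y)\crit(y)]\le kCD/J+kD/Q_1$. As $\E W(y)=1$, the choice of $J$ gives $\E Z\ge(1-2\kappa)|V|$.

A piece $X$ can only be heavy for $y$ if $|N(y)\cap X|\ge D/Q$. So $h(y)\le kCQ$, and each summand of $Z$ has absolute value $O(Q^2)$. If $y\notin X$, then changing the scale and status of $X$ leaves $W(y)$ fixed, changes $h(y)$ by at most $Q|N(y)\cap X|/D$, and changes $\crit(y)$ by at most $Q|N(y)\cap X|$. Hence it changes $Z$ by at most
\[c_X=O(Q^2)\Bigl(|X\cap V|+\frac1D\sum_{y\in V}|N(y)\cap X|\Bigr).\]
Each vertex of $X$ has at most one neighbor in $V$, so $c_X=O(Q^2)$ by Proposition~\ref{prop:pieces}\ref{pc:small}. Each vertex lies in at most $k$ pieces, so $\sum_Xc_X=O(Q^2D)$. Lemma~\ref{lem:freedman} now gives
\begin{equation}\label{eq:bad2}
\mathbb P\bigl[Z<(1-3\kappa)|V|\bigr]\le e^{-\Omega(D/Q^4)}.
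\end{equation}

The event in \eqref{eq:bad1} is determined by the pieces meeting $N(y)$, and the event in \eqref{eq:bad2} by the pieces meeting $V$ or its neighborhood. So each of these events shares a trial with $D^{O(1)}$ others, and Lemma~\ref{lem:lll} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:prepare}]
Fix an outcome as in Proposition~\ref{prop:weights}, and let $\ell\coloneqq\lceil(1+\eps/2)D/Q\rceil$, so that $\ell\ge\ell_0$ for large $D$. Keep each vertex $x$ that is not discarded with probability $W(x)/Q$, and put each part into a uniformly random one of $U_1,\dots,U_T$, making all choices independently. The expected number of vertices kept in a part is at least $(1+3\eps/4)D/Q$. A set $F\in\cF(y)$ meets each part at most once, so the number of kept vertices in $F\cap U_t$ is a sum of independent indicators. By Lemma~\ref{lem:freedman}, each of the following conditions fails with probability $e^{-\Omega(D/Q)}$, and so by Lemma~\ref{lem:lll} all of them can be satisfied simultaneously: each part keeps at least $\ell$ vertices, and
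\begin{equation}\label{eq:sample}
F\cap U_t\text{ contains at most }\frac{|F|+3\kappa D}{QT}\text{ kept vertices}
\end{equation}
whenever $y$ is not discarded, $F\in\cF(y)$, and $t\in[T]$. Let $H'$ be induced by $\ell$ kept vertices from each part. Taking $F=N(y)$ in \eqref{eq:sample} gives \ref{P1} with constant $C'$.

If $xy\in E(H')$, then $y\in N'(x)$. Indeed, otherwise some piece containing $x$ is heavy for $y$; it is active because $W(x)>0$, and so $y$ was discarded.

To verify \ref{P2}, let $S\subseteq V(H')$ have more than $\alpha\ell$ vertices. Choose $x_1\in S$ and set $Y\coloneqq N'(x_1)$. While some $x\in S$ satisfies $|Y\setminus N'(x)|>\delta D$, replace $Y$ by $Y\cap N'(x)$. We end with $Y=N'(x_1)\cap\dots\cap N'(x_j)$ for some $x_1,\dots,x_j\in S$ with $j\le r$, and with $S\subseteq\Phi(Y)$. All common neighbors of $x_1,\dots,x_j$ in $H'$ lie in $Y$. If $Y$ is not large, then by \eqref{eq:sample} each $U_t$ contains at most $(1+\eps/3)D/(QT)\le\rho\ell/T$ of them, as required.

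If $Y$ is large, then $|\Phi(Y)|<\kappa D$. Applying \eqref{eq:sample} to $N(y)\cap\Phi(Y)$ and summing over $t$, we see that each neighbor $y$ of $x_1$ in $H'$ has at most $4\kappa\ell$ neighbors in $S$. There are at most $C'\ell$ such $y$. By averaging, there is $x\in S$ such that $\{x_1,x\}$ has codegree at most $4\kappa C'\ell/\alpha\le\rho\ell/T$ in $H'$. This proves \ref{P2}.
\end{proof}

\section{Decomposing the adjacency matrix}\label{sec:decomp}

In this section and the next, given $C,r\in\N$ and $\rho\in(0,1)$, we let
\[R\coloneqq\frac{8rC}{1-\rho}\qquad\text{and}\qquad\sigma\coloneqq\frac{1+\rho}2.\]
In the following lemma, $P$ describes the hard edges and $B$ is pseudorandom. It is essential that $R$ does not depend on $T$ or $\eta$.

\begin{lemma}\label{lem:decomp}
For all $C,r,T\in\N$ and $\rho,\eta\in(0,1)$ there exist $\alpha\in(0,1)$ and $K>0$ such that the following holds. Let $H$ be a $(C,r,\rho,T,\alpha,\ell)$-prepared cover, let $t\in[T]$, and let $A$ be the submatrix of its adjacency matrix with rows $U_t$ and columns $V(H)$. Then there are real matrices $P$, $B$, and $a=P+B$, with the same rows and columns, such that
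\begin{enumerate}[(a)]
\item\label{d:entries} $a(x,y)=1$ if $xy\in E(H)$, and $-R\le a(x,y)\le0$ otherwise; also $0\le P\le A$ entrywise,
\item\label{d:sums} $\sum_y|a(x,y)|\le3C\ell$ for every $x$, and $\sum_x|a(x,y)|\le3C\ell/T$ for every $y$,
\item\label{d:local} $a(x,y)=0$ unless $H$ has a walk of length three from $x$ to $y$, and $\sum_{y\in V}|a(x,y)|\le K$ for every $x$ and every part $V$,
\end{enumerate}
and such that for every $S\subseteq U_t$ with $|S|\le\ell/\eta$,
\begin{enumerate}[(a),resume]
\item\label{d:soft} $\sum_{x\in S}|(Bh)(x)|\le\eta\ell^{3/2}\|h\|_2$ for every $h\in\mathbb R^{V(H)}$, and
\item\label{d:hard} all but at most $\eta\ell$ vertices $y$ satisfy $\sum_{x\in S}P(x,y)\le\sigma\ell/T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda\coloneqq C/\eta^7$ and $\beta\coloneqq(1-\rho)/(8T)$. Choose $\delta>0$, and then $\kappa>0$, so that
\begin{equation}\label{eq:deltakappa}
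(2C\delta)^{1/2}\eta^{-3/2}\beta^{-2}\le\eta/2\qquad\text{and}\qquad r\kappa(\delta^{-2}+4)\le\beta.
\end{equation}
By \ref{P1}, the row sums of $A$ are at most $C\ell$ and its column sums are at most $C\ell/T$. Let $Z\coloneqq\ell^{-2}AA^\tp A$. Call $(x,y)$ an \textit{edge} if $A(x,y)=1$, and \textit{free} if $A(x,y)=0$ and $Z(x,y)\ge\delta$.

Consider the compact set of matrices with entries in $[0,1]$ on edges, in $[-R,0]$ on free pairs, and equal to zero elsewhere. Choose $B$ in this set to minimize
\[\frac{\lambda}{4\ell^2}\tr\bigl((BB^\tp)^2\bigr)-\sum_{\text{edges}}B(x,y)-\frac12\sum_{\text{free}}B(x,y).\]
Let $P\coloneqq1-B$ on edges and $P\coloneqq0$ elsewhere. Then \ref{d:entries} holds. The gradient of the first term is $Y\coloneqq\lambda\ell^{-2}BB^\tp B$. Varying one entry of $B$ at a time, we find that
\begin{equation}\label{eq:kkt}
\begin{aligned}
&\text{on edges:}&B>0&\implies Y\le1,\qquad&B<1&\implies Y\ge1;\\
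&\text{on free pairs:}&B<0&\implies Y\ge\tfrac12,\qquad&B>-R&\implies Y\le\tfrac12.
\end{aligned}
\end{equation}
Hence $Y(x,y)B(x,y)$ is at most $1$ on edges and at most $-|B(x,y)|/2$ on all other pairs. Summing along row $x$ and along column $y$ gives
\begin{align}
\lambda\ell^{-2}(BB^\tp)^2(x,x)+\frac12\sum_{y:A(x,y)=0}|B(x,y)|&\le C\ell,\label{eq:row}\\
\lambda\ell^{-2}(B^\tp B)^2(y,y)+\frac12\sum_{x:A(x,y)=0}|B(x,y)|&\le C\ell/T.\label{eq:col}
\end{align}
The first terms on the left are nonnegative, so \ref{d:sums} follows. Since each vertex has at most one neighbor in a part $V$, we have $\sum_{y\in V}Z(x,y)\le C^2$. Thus \ref{d:local} holds with $K\coloneqq1+RC^2/\delta$.

Now fix $S\subseteq U_t$ with $|S|\le\ell/\eta$. Suppose that a matrix $E$ satisfies $(EE^\tp)^2(x,x)\le\gamma\ell^3$ for all $x$, and that $\tau$ is a vector supported on $S$ with entries in $[-1,1]$. By the Cauchy--Schwarz inequality,
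\begin{equation}\label{eq:c4}
\|E^\tp\tau\|_2^2=\tau^\tp EE^\tp\tau\le|S|\Bigl(\sum_{x\in S}(EE^\tp)^2(x,x)\Bigr)^{1/2}\le\gamma^{1/2}\eta^{-3/2}\ell^3.
\end{equation}
By \eqref{eq:row}, we can apply this to $E=B$ with $\gamma=\eta^7$. Taking $\tau$ to be the signs of $Bh$ on $S$ proves \ref{d:soft}.

It remains to prove \ref{d:hard}. Let $A_0$ be the indicator matrix of the edges on which $Z<2\delta$. Then $(A_0A_0^\tp)^2(x,x)\le\sum_y\ell^2Z(x,y)A_0(x,y)\le2C\delta\ell^3$. By \eqref{eq:c4} with $\tau=\one_S$ and by \eqref{eq:deltakappa}, all but at most $\eta\ell/2$ vertices $y$ satisfy
\begin{equation}\label{eq:A0}
\sum_{x\in S}A_0(x,y)\le\beta\ell.
\end{equation}

Next we group together similar columns. The restriction to $S$ of column $y$ of $Y$ is $G_1B_y$, where $B_y$ is column $y$ of $B$, and $G_1$ consists of the rows of $\lambda\ell^{-2}BB^\tp$ indexed by $S$. By \eqref{eq:row} and \eqref{eq:col}, we have $\|G_1\|_F^2\le C\lambda/\eta$ and $\|B_y\|_2^2\le3RC\ell$. Similarly, the restriction to $S$ of column $y$ of $Z$ is $G_2A_y$, where $\|G_2\|_F^2\le C^3/\eta$ and $\|A_y\|_2^2\le C\ell$. Apply Proposition~\ref{prop:net} to the vectors $B_y/\sqrt\ell$ and $A_y/\sqrt\ell$, and take the common refinement. We obtain a partition of $V(H)$ into at most $N$ classes, where $N$ depends only on $C,r,T,\rho,\eta$, such that any $y,y'$ in the same class satisfy
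\begin{equation}\label{eq:twins}
\sum_{x\in S}\bigl(Y(x,y)-Y(x,y')\bigr)^2\le\kappa\ell\qquad\text{and}\qquad\sum_{x\in S}\bigl(Z(x,y)-Z(x,y')\bigr)^2\le\kappa\ell.
\end{equation}
Let $\alpha\coloneqq\eta/(2N)$. At most $\eta\ell/2$ vertices lie in classes of size at most $\alpha\ell$. So it suffices to consider a vertex $y$ that satisfies \eqref{eq:A0} and lies in a larger class. By \ref{P2}, this class contains vertices $y_1,\dots,y_j$, with $j\le r$, that have at most $\rho\ell/T$ common neighbors in $U_t$.

Let $x\in S$ satisfy $P(x,y)>0$ and $A_0(x,y)=0$. Then $Z(x,y)\ge2\delta$, and $Y(x,y)\ge1$ by \eqref{eq:kkt}. If $x$ is not adjacent to $y_i$, then by \eqref{eq:kkt} we have
\[Z(x,y_i)<\delta,\qquad\text{or}\qquad Y(x,y_i)\le\tfrac12,\qquad\text{or}\qquad B(x,y_i)=-R.\]
By \eqref{eq:twins} and \eqref{eq:col}, for each $i$ these three cases account for at most $\kappa\ell/\delta^2$, $4\kappa\ell$, and $2C\ell/(TR)$ such vertices $x$, respectively. Altogether,
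\[\sum_{x\in S}P(x,y)\le\beta\ell+\frac{\rho\ell}T+r\kappa(\delta^{-2}+4)\ell+\frac{2rC\ell}{TR}\le\frac{\sigma\ell}T,\]
as desired.
\end{proof}

\section{Proof of Lemma~\ref{lem:nibble}}\label{sec:nibble}

Given $C$, $r$, and $\rho$, let
\[b\coloneqq\frac1{1-\sigma},\quad c\coloneqq24R^2Cb,\quad M_0\coloneqq2ce^c+2,\quad M\coloneqq48CM_0,\quad\theta\coloneqq\frac1{12CM}.\]
Let $T$ be sufficiently large in terms of these constants. In particular, $m\coloneqq3CM/T$ satisfies $4R^2m\le1$. Choose $\eta\in(0,1)$ with $(M^3\eta)^{1/2}+3M^2\eta\le m^3$, and take $\alpha$ and $K$ from Lemma~\ref{lem:decomp}. Let $H$ be a $(C,r,\rho,T,\alpha,\ell)$-prepared cover with $\ell$ sufficiently large, and let $a_t=P_t+B_t$ be given by Lemma~\ref{lem:decomp} for each $t\in[T]$. In this section, asymptotic notation refers to $\ell\to\infty$ with all of these constants fixed.

\subsection{The random procedure}
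We define random weights $w_t\colon V(H)\to[0,M]$, starting from $w_0\coloneqq1$. In round $t\in[T]$, each part $V\subseteq U_t$ independently \textit{picks} at most one of its vertices, picking $x$ with probability
\[p_t(x)\coloneqq\frac{w_{t-1}(x)}{\max\{\ell,w_{t-1}(V)\}}\le\frac M\ell.\]
Let $I_t$ be the set of vertices picked. For every $y\in V(H)$, let $d_t(y)\coloneqq\sum_{x\in U_t}p_t(x)a_t(x,y)$, and let
\[\widetilde w_t(y)\coloneqq w_{t-1}(y)\bigl(1+d_t(y)\bigr)\prod_{z\in I_t}\bigl(1-a_t(z,y)\bigr),\qquad w_t(y)\coloneqq\min\{M,\widetilde w_t(y)\}.\]
By Lemma~\ref{lem:decomp}\ref{d:sums},
\[|d_t(y)|\le m_t(y)\coloneqq\sum_{x\in U_t}p_t(x)|a_t(x,y)|\le m\le\tfrac12,\]
so all weights are nonnegative. Every neighbor of a vertex of $I_t$ has weight zero from round $t$ onwards. In particular, vertices picked in different rounds are never adjacent.

We write $\E_t$ for expectation conditional on the rounds before $t$. Define $e_t(y)$ by
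\begin{equation}\label{eq:linear}
\widetilde w_t(y)=w_{t-1}(y)\Bigl(1+d_t(y)-\sum_{z\in I_t}a_t(z,y)\Bigr)+e_t(y).
\end{equation}
If $\Pi\coloneqq\prod_{z\in I_t}(1-a_t(z,y))$ and $X\coloneqq\sum_{z\in I_t}a_t(z,y)$, then
\[e_t(y)=w_{t-1}(y)\bigl((1+d_t(y))(\Pi-1+X)-d_t(y)X\bigr).\]
Expanding the product and using independence gives $\E_t|\Pi-1+X|\le e^m-1-m\le m^2$. Since $\E_t|X|\le m$, we conclude that
\begin{equation}\label{eq:error}
\E_t|e_t(y)|\le3Mm^2.
\end{equation}

\subsection{Expectations}
Write $\langle f,w\rangle\coloneqq\ell^{-1}\sum_yf(y)w(y)$. A \textit{test} is a deterministic function $f\colon V(H)\to[0,1]$ with $\langle f,1\rangle\le3C/T$. Let
\[b_t\coloneqq\frac1{1-\sigma t/T}\le b\qquad\text{and}\qquad\ex_t(f)\coloneqq\bigl(\langle f,w_t\rangle-b_t\langle f,1\rangle\bigr)_+.\]
The following is the key estimate.

\begin{lemma}\label{lem:tests}
Every test $f$ satisfies $\E\ex_t(f)\le T^{-3/2}$ for all $0\le t\le T$.
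\end{lemma}

\begin{proof}
Let $\xi_t$ be the supremum of $\E\ex_t(f)$ over all tests, so $\xi_0=0$. Fix $t\in[T]$ and a test $f$, and let
\[S\coloneqq\Bigl\{x\in U_t:\sum_y|a_t(x,y)|f(y)\ge\eta\ell\Bigr\}.\]
This set is deterministic. Since $\sum_{x,y}|a_t(x,y)|f(y)\le(3C\ell/T)^2\le\ell^2$, we have $|S|\le\ell/\eta$. Let $h\coloneqq fw_{t-1}$ (the pointwise product), and let $\psi\coloneqq a_th/\ell$, $\psi_P\coloneqq P_th/\ell$, and $\psi_B\coloneqq B_th/\ell$. For a function $\phi$ on $U_t$, put $\Lambda(\phi)\coloneqq\sum_xp_t(x)\phi(x)-\sum_{z\in I_t}\phi(z)$. By \eqref{eq:linear},
\begin{equation}\label{eq:split}
\langle f,w_t\rangle\le\langle f,w_{t-1}\rangle+\Lambda(\psi\one_{U_t\setminus S})+\Lambda(\psi_B\one_S)+\Lambda(\psi_P\one_S)+\langle f,|e_t|\rangle.
\end{equation}
We bound the last four terms in turn.

For $x\notin S$ we have $|\psi(x)|\le M\eta$, and $\sum_x|\psi(x)|\le M\ell$. Since the parts pick independently,
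\[\E_t|\Lambda(\psi\one_{U_t\setminus S})|\le\Bigl(\sum_{x\in U_t\setminus S}p_t(x)\psi(x)^2\Bigr)^{1/2}\le(M^3\eta)^{1/2}.\]
Since $\|h\|_2\le M\sqrt\ell$, Lemma~\ref{lem:decomp}\ref{d:soft} gives
\[\E_t|\Lambda(\psi_B\one_S)|\le\frac{2M}\ell\sum_{x\in S}|\psi_B(x)|\le2M^2\eta.\]

For each vertex $y$, let $f_y(x)\coloneqq P_t(x,y)$ for $x\in S$, and $f_y(x)\coloneqq0$ otherwise. Each $f_y$ is a test, so $\langle f_y,w_{t-1}\rangle\le M$. By Lemma~\ref{lem:decomp}\ref{d:hard}, all but at most $\eta\ell$ vertices $y$ satisfy $\langle f_y,1\rangle\le\sigma/T$. As $\psi_P\ge0$ and $p_t\le w_{t-1}/\ell$,
\begin{align*}
\Lambda(\psi_P\one_S)&\le\sum_{x\in S}p_t(x)\psi_P(x)\le\frac1\ell\sum_yh(y)\langle f_y,w_{t-1}\rangle\\
&\le\frac{\sigma b_{t-1}}T\langle f,w_{t-1}\rangle+\frac M\ell\sum_yf(y)\ex_{t-1}(f_y)+M^2\eta.
\end{align*}
The middle term on the last line has expectation at most $m\xi_{t-1}$. Finally, $\E\langle f,|e_t|\rangle\le3m^3$ by \eqref{eq:error}.

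We have $b_{t-1}(1+\sigma b_{t-1}/T)\le b_t$. So subtracting $b_t\langle f,1\rangle$ from \eqref{eq:split}, and taking positive parts and expectations, we obtain
\[\xi_t\le(1+b/T+m)\xi_{t-1}+4m^3.\]
Hence $\xi_t\le4Tm^3e^{b+3CM}=108C^3M^3e^{b+3CM}T^{-2}$, which is at most $T^{-3/2}$ since $T$ is large.
\end{proof}

We can now show that the truncation at $M$ loses little weight.

\begin{lemma}\label{lem:mean}
Every vertex $y$ satisfies $\E w_\tau(y)\ge1-\theta/2$ for all $0\le\tau\le T$.
\end{lemma}

\begin{proof}
We omit $y$ from the notation and write $a_x\coloneqq a_t(x,y)$. Using independence and $1+u\le e^u$,
\begin{align*}
\E_t\widetilde w_t^3&=w_{t-1}^3(1+d_t)^3\prod_{V\subseteq U_t}\Bigl(1+\sum_{x\in V}p_t(x)\bigl((1-a_x)^3-1\bigr)\Bigr)\\
&\le w_{t-1}^3\exp\Bigl(\sum_xp_t(x)(3a_x^2-a_x^3)\Bigr)\le w_{t-1}^3\exp(4R^2m_t)\le w_{t-1}^3(1+8R^2m_t).
\end{align*}
The function $f(x)\coloneqq|a_x|/R$, extended by zero outside $U_t$, is a test, and
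\[m_t\le R\langle f,w_{t-1}\rangle\le3Cb/T+R\ex_{t-1}(f).\]
By Lemma~\ref{lem:tests}, and since $T$ is large,
\[\E\widetilde w_t^3\le(1+c/T)\E w_{t-1}^3+8R^3M^3T^{-3/2}\le(1+c/T)\E w_{t-1}^3+1/T.\]
It follows by induction that $\E w_t^3\le2e^c$, and hence that $\E\widetilde w_t^3-\E w_{t-1}^3\le(2ce^c+1)/T$. Since $M^2(\widetilde w_t-w_t)\le\widetilde w_t^3-w_t^3$, we deduce that
\[M^2\sum_{t=1}^\tau\E[\widetilde w_t-w_t]\le\sum_{t=1}^\tau\bigl(\E\widetilde w_t^3-\E w_{t-1}^3\bigr)+1-\E w_\tau^3\le M_0.\]
By \eqref{eq:linear} and \eqref{eq:error}, we also have $\E\widetilde w_t\ge\E w_{t-1}-3Mm^2$. Therefore $\E w_\tau\ge1-M_0/M^2-3Mm^2T$. Here $M_0/M^2=\theta/4$, and $3Mm^2T=27C^2M^3/T\le\theta/4$.
\end{proof}

\subsection{Concentration}
The total weight of a part is highly concentrated, because a single pick has only a bounded effect on its conditional expectation.

\begin{lemma}\label{lem:conc}
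For every part $V_0$ and $0\le\tau\le T$, we have $\mathbb P[w_\tau(V_0)<(1-\theta)\ell]\le e^{-\Omega(\ell)}$.
\end{lemma}

\begin{proof}
For $t\le\tau$ and $w\in[0,M]^{V(H)}$, let $\Psi_t(w)$ be the expectation of $w_\tau(V_0)$ when the procedure is started after round $t$ with weights $w$. Let $h_\tau\coloneqq\one_{V_0}$. For $t=\tau,\dots,1$, define
\[g_t(x)\coloneqq\sum_y|a_t(x,y)|h_t(y),\qquad h_{t-1}(x)\coloneqq h_t(x)+3M\left(\frac{g_t(x)}\ell+\frac{Mg_t(V_x)}{\ell^2}\right),\]
where $V_x$ is the part containing $x$, and $g_t\coloneqq0$ outside $U_t$. By downward induction on $t$ and Lemma~\ref{lem:decomp}\ref{d:sums} and \ref{d:local},
\begin{equation}\label{eq:norms}
\|h_t-\one_{V_0}\|_\infty=O(1/\ell),\quad\|h_t\|_1=O(\ell),\quad\|g_t\|_\infty=O(1),\quad\|g_t\|_1=O(\ell^2).
\end{equation}
Indeed, $\|g_t\|_\infty\le K+3C\ell\|h_t-\one_{V_0}\|_\infty$ and $\|g_t\|_1\le3C\ell\|h_t\|_1$, and these give the bounds for $h_{t-1}$. We claim that
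\begin{equation}\label{eq:lip}
|\Psi_t(w)-\Psi_t(w')|\le\sum_yh_t(y)|w(y)-w'(y)|.
\end{equation}
We will use the elementary inequality
\begin{equation}\label{eq:cap}
|\min\{M,uv\}-\min\{M,u\}|\le M|v-1|\qquad(u,v\ge0).
\end{equation}

The claim is clear for $t=\tau$. Suppose that it holds for some $t\ge1$. Run round $t$ from $w$ and from $w'$, using primes for the second run. For $x\in U_t$,
\begin{equation}\label{eq:pdiff}
|p_t(x)-p_t'(x)|\le\frac{|w(x)-w'(x)|}\ell+\frac M{\ell^2}\sum_{x'\in V_x}|w(x')-w'(x')|.
\end{equation}
Couple the two picks maximally in each part, independently for different parts. Then $x\in I_t\triangle I_t'$ with probability $|p_t(x)-p_t'(x)|$. Changing one factor at a time and using \eqref{eq:cap},
\begin{align*}
|w_t(y)-w_t'(y)|\le{}&|w(y)-w'(y)|\,(1+d_t(y))\prod_{z\in I_t}(1-a_t(z,y))\\
&+2M|d_t(y)-d_t'(y)|+M\sum_{z\in I_t\triangle I_t'}|a_t(z,y)|.
\end{align*}
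The coefficient of $|w(y)-w'(y)|$ has expectation at most $(1+d_t(y))e^{-d_t(y)}\le1$. Hence
\[\E|w_t(y)-w_t'(y)|\le|w(y)-w'(y)|+3M\sum_x|a_t(x,y)|\,|p_t(x)-p_t'(x)|.\]
Multiplying by $h_t(y)$, summing over $y$, and using \eqref{eq:pdiff} proves \eqref{eq:lip} for $t-1$.

Now reveal the picks one part at a time, round by round, and consider the Doob martingale of $w_\tau(V_0)$. Suppose that a part $V\subseteq U_t$ picks $x$ instead of nothing. By \eqref{eq:cap}, each $w_t(y)$ changes by at most $M|a_t(x,y)|$, so by \eqref{eq:lip}, $\Psi_t(w_t)$ changes by at most $Mg_t(x)$. The increment at $V$ therefore has absolute value at most $2M\|g_t\|_\infty$ and conditional variance at most $(M^3/\ell)\sum_{x\in V}g_t(x)^2$. By \eqref{eq:norms}, the increments are $O(1)$ and the variances sum to $O(\ell)$. The result follows from Lemmas~\ref{lem:freedman} and~\ref{lem:mean}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:nibble}]
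Order the parts within each $U_t$. A part $V\subseteq U_t$ \textit{fails} if it picks no vertex, or if it picks a neighbor of a vertex picked by an earlier part of $U_t$. The picks of the parts that do not fail form an independent set $I$.

Call $V\subseteq U_t$ \textit{typical} if $w_{t-1}(V)\ge(1-\theta)\ell$ and $\sum_{z\in I_t}|N(z)\cap V|\le2CM\ell/T$. Given the earlier rounds, this last sum is a sum of independent indicators, and its mean is at most $CM\ell/T$ by \ref{P1}. So by Lemmas~\ref{lem:freedman} and~\ref{lem:conc}, $V$ is typical with probability $1-e^{-\Omega(\ell)}$. Let $q_V$ be the probability that $V$ fails, conditional on the picks of all parts before it. On every outcome in which $V$ is typical,
\[q_V\le\theta+\frac M\ell\cdot\frac{2CM\ell}T\le2\theta.\]

Fix a vertex $x$, and let $\mathcal N(x)$ be the set of the at most $C\ell$ parts containing a neighbor of $x$. The variables $\one[V\text{ fails}]-q_V$ for $V\in\mathcal N(x)$ are martingale increments of absolute value at most one. So with probability $1-e^{-\Omega(\ell)}$, their sum is at most $\theta C\ell$ and all parts in $\mathcal N(x)$ are typical. Together with Lemma~\ref{lem:conc}, this shows that each of the following bad events has probability $e^{-\Omega(\ell)}$:
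\begin{itemize}
\item for a vertex $x$, more than $3\theta C\ell$ parts in $\mathcal N(x)$ fail;
\item for a part $V$, we have $w_T(V)<\ell/2$.
\end{itemize}

We may generate the picks from independent uniform variables in $[0,1]$, one for each part. Join two parts if $H$ has a walk of length three between them. This auxiliary graph has maximum degree at most $C^3\ell^4$, and it joins any two parts with an edge of $H$ between them. By Lemma~\ref{lem:decomp}\ref{d:local} and induction, the values of $w_t$ on a part are determined by the variables of the parts within distance $t$ of it. Hence each bad event is determined by the variables within distance $T+2$ of the part concerned, and it shares a variable with $\ell^{O(1)}$ other bad events. By Lemma~\ref{lem:lll}, there is an outcome in which no bad event occurs.

In each failed part, retain the vertices $y$ with $w_T(y)>0$. There are at least $\ell/(2M)$ of them, and none has a neighbor in $I$. The retained vertices induce a graph of maximum degree at most $3\theta C\ell=\ell/(4M)$. By Theorem~\ref{thm:haxell}, they contain an independent set with one vertex in each failed part. Its union with $I$ is an independent transversal of $H$.
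\end{proof}

\end{document}
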